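\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,bm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\BB}{\mathcal B}
\newcommand{\PP}{\mathcal P}
\newcommand{\XX}{\mathcal X}
\newcommand{\pp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\bmu}{{\bm\mu}}
\newcommand{\bnu}{{\bm\nu}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}

\title{Equidistribution of Unit Roots of CM Elliptic Curves via Friable Lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

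\begin{document}
\maketitle

\begin{abstract}
Let $E/\Q$ be an elliptic curve with complex multiplication, and let $u_p\in\Z_p$ be the unit root of Frobenius at an ordinary prime $p$. We prove that, as $p$ varies, $u_p^k$ is equidistributed modulo $p^m$ exactly when $k\neq0$ and $k\notin[m,2m]$, with a power saving in the Weyl sums. More generally, we find the limiting law of the $p$-adic fractional part of every integral Laurent polynomial in the two Frobenius eigenvalues. It follows that the $p$-adic digits of $u_p$ after the first are jointly equidistributed, and that $((p-1)/3)!^3$ and $((p-1)/4)!^4$ are equidistributed modulo $p$. The main tool is a way of covering a box almost uniformly by lines on which the relevant phase has a friable period.
\end{abstract}

\section{Introduction}

In 1920, Hecke \cite{hecke} proved that the prime elements of an imaginary quadratic field are equidistributed in sectors. Combined with Deuring's theory of complex multiplication, this describes how the Frobenius eigenvalues of a CM elliptic curve $E/\Q$ vary with $p$ when they are viewed as complex numbers. At a fixed finite place they are described by the Chebotarev density theorem. There is one more place at which to look at them, namely $p$ itself.

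At a prime $p$ of good ordinary reduction, the polynomial $T^2-a_pT+p$ has exactly one root $u_p$ in $\Z_p^\times$, the \emph{unit root}. Its first digit is $a_p\bmod p$, which Hasse's bound confines to a vanishing proportion of the residues. No such constraint is visible for the later digits, or for $u_p^{-1}\bmod p$, and one expects these to behave randomly. Heuristics of this kind are in common use, for instance in predicting the non-ordinary primes of a modular form \cite{gouvea}. They are hard to justify because the modulus moves with the prime.

Here we settle the question for CM curves. Write $\{\cdot\}_p$ for the natural map $\Q_p\to\Q_p/\Z_p\cong\Z[1/p]/\Z\subset\R/\Z$. We say that a sequence $c_p\in\Z_p$ is \emph{equidistributed modulo $p^m$} if the points $\{c_p/p^m\}_p$ are equidistributed in $\R/\Z$ as $p$ grows. The next two statements will be deduced from Theorem~\ref{thm:main}, which treats all Laurent polynomials in the Frobenius eigenvalues at once.

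\begin{theorem}\label{thm:powers}
Let $E/\Q$ be an elliptic curve with complex multiplication, let $k\in\Z$, and let $m\geq1$. As $p$ runs over the ordinary primes of $E$, the sequence $u_p^k$ is equidistributed modulo $p^m$ if and only if $k\neq0$ and $k\notin[m,2m]$. In that case, for every integer $h\neq0$ there is $\delta>0$ such that
\[
\sum_{\substack{p\leq X\\ p\text{ ordinary}}}e\bigl(\{hu_p^k/p^m\}_p\bigr)\ll X^{1-\delta}.
\]
\end{theorem}

\begin{theorem}\label{thm:digits}
\begin{enumerate}[label=(\alph*)]
\item Let $E$ be as above and write $u_p=\sum_{i\geq0}d_i(p)p^i$ with $0\leq d_i(p)<p$. For every $r\geq1$, the vectors $(d_1(p)/p,\dots,d_r(p)/p)$ are equidistributed in $[0,1]^r$.
\item The sequence $\left(\frac{p-1}3\right)!^{\,3}$, for $p\equiv1\pmod3$, is equidistributed modulo $p$. So is the sequence $\left(\frac{p-1}4\right)!^{\,4}$, for $p\equiv1\pmod4$.
\end{enumerate}
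\end{theorem}

The exceptions in Theorem~\ref{thm:powers} have a simple source. If $k\geq m$, then $u_p^k$ is congruent modulo $p^m$ to the trace of the $k$th power of Frobenius, an integer of size at most $2p^{k/2}$. For $k\leq2m$ this integer is too small to equidistribute. For $k>2m$ the same congruence gives an archimedean exponential sum, and classical methods apply. The substance of the theorem is the range $k<m$, in which we know of no earlier equidistribution result for any curve.

The closest earlier work is that of Duke, Friedlander, and Iwaniec \cite{dfi95} and T\'oth \cite{toth}, who used the spectral theory of automorphic forms to show that the roots of a \emph{fixed} irreducible quadratic are equidistributed modulo primes. Hrushovski \cite{hrushovski} discusses the corresponding question for general algebraic numbers. The unit root is instead a root of a quadratic that changes with $p$. Transcendence properties of $(a_p\bmod p)_p$ in the ring $\prod_p\F_p/\bigoplus_p\F_p$ are studied by Matsusaka and Seki \cite{ms}. The factorials in Theorem~\ref{thm:digits}(b) go back to Gauss and Jacobi; see \cite{cd} for a survey centered on their multiplicative orders.

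To see the analytic difficulty, let $p=a^2+b^2$ and consider the inverse $a^*$ of $a$ modulo $p$. Up to a negligible error, $a^*/p$ is congruent to $-(b^*)^2/a$ modulo $1$, where $b^*$ is the inverse of $b$ modulo $a$. This is an additive relative of the spin $(\frac ba)$, whose equidistribution was proved by Friedlander and Iwaniec \cite{fi}. Like them, and like Friedlander, Iwaniec, Mazur, and Rubin \cite{fimr}, we reach the primes through linear sums of small level and bilinear sums in the full range. For spins, the bilinear estimate comes from twisted multiplicativity. Our phase has no such property. The bounds for bilinear forms with Kloosterman fractions in \cite{dfi97} do not apply directly either, since our numerators depend on the variables.

We use the $q$-analogue of van der Corput's method, due to Heath-Brown \cite{hb78} and Graham and Ringrose \cite{gr}. It bounds very short sums whose modulus is \emph{friable}, meaning free of large prime factors. Hooley \cite{hooley} used reciprocity to convert roots of a congruence into short Kloosterman sums, and Heath-Brown \cite{hb01} estimated such sums by keeping only the moduli that factor well. Discarding the other moduli is harmless when one seeks a lower bound, but not when one seeks cancellation. Our main point is that nothing is lost if the direction of summation is allowed to vary.

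The proof relies on complex multiplication throughout, and we prove nothing about curves without it. We also do not determine the distribution of the factorials in Theorem~\ref{thm:digits}(b) themselves, only of the stated powers.

\subsection{Outline of the argument}

The proof falls into three parts.
\begin{enumerate}
\item In Section~\ref{sec:curves} we write our Weyl sum as the sum of a function $W$ over the prime elements of the CM field. If $\alpha(t)$ is a polynomial, then $W(\alpha(t))$ is a smooth phase times a periodic function of $t$, and the period divides a power of the resultant of $\alpha$ and $\bar\alpha$. When this resultant is friable and has one prime factor of a generic kind, the sum over $t$ cancels.

\item In Section~\ref{sec:cover} we show that the sum of an arbitrary bounded function over a box is, up to a power saving, a weighted average of its sums over lines with friable resultants. We construct a weight on friable numbers whose Fourier transform is close to that of the constant $1$. Cauchy--Schwarz then gives the claim for additive characters, and invariance along the lines extends it to all functions.

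\item In Section~\ref{sec:primes} we combine these results to bound linear and bilinear sums of $W$. We treat the purely archimedean case separately and finish with Vaughan's identity.
\end{enumerate}

\subsection{Notation}

\begin{itemize}
\item $K\subset\mathbb C$ is the CM field of $E$, and $\OO=\Z+\Z\tau$ is its ring of integers. Since $E$ is defined over $\Q$, the ring $\OO$ is a principal ideal domain. We identify it with $\Z^2$ through the basis $1,\tau$. A bar on a polynomial or rational function conjugates its coefficients.
\item For ordinary $p$ we put $x_p=u_p$ and $y_p=p/u_p$, and we define $\theta_p\in[0,\pi]$ by $a_p=2\sqrt p\cos\theta_p$. By Hecke's theorem, $\theta_p$ is equidistributed in $[0,\pi]$.
\item $\RR$ denotes either $\Z$ or $\OO$, and $d\in\{1,2\}$ is its rank. The \emph{norm} of $z\in\RR$ is $|z|^d$. The box $\BB(B)\subset\RR$ consists of the elements whose coordinates lie in $[-B,B]$.
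\item For a prime $\pp$ of $\OO$ and $\xi\in K$, we write $[\xi]_\pp$ for the $\pp$-primary component of $\xi$ in $K/\OO$. Thus $\xi\equiv\sum_\pp[\xi]_\pp$. The trace induces a map $K/\OO\to\Q/\Z$.
\item We write $e(x)=e^{2\pi ix}$ and $[N]=\{1,\dots,N\}$, and $\E$ denotes an average. A function is \emph{$1$-bounded} if its absolute value is at most $1$.
\item We write $\mathcal C$ for complex conjugation. We use the box form of Cauchy--Schwarz (see \cite[Appendix B]{gt}): if $b_i(h_1,\dots,h_J)$ is $1$-bounded and independent of $h_i$, then
\begin{equation}\label{eq:box}
\Bigl|\E_h\,\varphi(h)\prod_{i=1}^Jb_i(h)\Bigr|^{2^J}\leq\E_{h^0,h^1}\prod_{\sigma\in\{0,1\}^J}\mathcal C^{|\sigma|}\varphi(h_1^{\sigma_1},\dots,h_J^{\sigma_J}).
\end{equation}
\item The number $X$ is large and $\varepsilon>0$ is arbitrarily small. Implied constants may depend on $E$, on $\varepsilon$, and on the data $F,n,\vartheta$ introduced below. The exponent $\delta>0$ may depend on $E,F,n,\vartheta$ and may change between statements.
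\end{itemize}

\section{Unit Roots Along Polynomial Curves}\label{sec:curves}

In this section we extend the summand of our Weyl sum from primes to all of $\OO$, and we study its restriction to lines and to products of two lines.

\subsection{The obvious constraints}

A symmetric element of $\Z[x^{\pm1},y^{\pm1}]$ is an integral polynomial in $x+y$ and $(xy)^{\pm1}$. Its value at $(x_p,y_p)$ therefore lies in $\Z[1/p]$ and equals its value at the complex eigenvalues $\sqrt p\,e^{\pm i\theta_p}$.

\begin{definition}\label{def:trivial}
We call $F\in\Z[x^{\pm1},y^{\pm1}]$ \emph{trivial} if $F=I+S$, where $I\in\Z[x^{\pm1},y]$ and $S$ is symmetric with all its monomials of total degree at most $0$.
\end{definition}

\begin{lemma}\label{lem:trivial}
If $F$ is trivial, there is an even real trigonometric polynomial $\phi$ such that $\{F(x_p,y_p)\}_p\equiv\phi(\theta_p)+O(p^{-1/2})\pmod1$. This sequence is not equidistributed.
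\end{lemma}
\begin{proof}
The value $I(x_p,y_p)$ is $p$-integral. The degree $0$ part of $S$ gives $\phi(\theta_p)$, and the rest of $S$ is $O(p^{-1/2})$. Since $\phi'(0)=0$, the primes with $\theta_p\leq\eta$ give limiting mass $\gg\eta$ to an arc of length $O(\eta^2)$.
\end{proof}

\begin{lemma}\label{lem:decomp}
Every $F\in\Z[x^{\pm1},y^{\pm1}]$ is uniquely a sum $F_0+F_-+F_+$, where $F_0$ is trivial, $F_-$ involves only monomials $x^ay^b$ with $a<b<0$, and $F_+$ involves only those with $b<0<a+b$. In particular, a nonzero integer multiple of a nontrivial polynomial is nontrivial.
\end{lemma}
\begin{proof}
Take a monomial $x^ay^b$ of neither listed type. It is trivial if $b\geq0$ or $a=b$. Otherwise $b<0$, $b<a$ and $a+b\leq0$, and we write
\begin{equation}\label{eq:swap}
x^ay^b=(x^ay^b+x^by^a)-x^by^a.
\end{equation}
The bracket is trivial. The last monomial is trivial if $a\geq0$, and is of the type allowed in $F_-$ if $a<0$.

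For uniqueness, suppose $I+S=F_-+F_+$. No monomial with $b<0<a+b$ occurs on the left, so $F_+=0$. If $a<b<0$, then $x^by^a$ occurs neither in $I$ nor in $F_-$, so it does not occur in $S$. By symmetry neither does $x^ay^b$, and so $F_-=0$.
\end{proof}

\subsection{The function $W$}

Fix a nontrivial $F$ and an integer $n$. Write $F_0=I+S$ as in Definition~\ref{def:trivial}, with the constant term placed in $I$, and define the symmetric polynomial
\[
G(x,y)=S(x,y)+F_+(x,y)+F_+(y,x).
\]
For $\alpha\in\OO\setminus\{0\}$ put
\[
W(\alpha)=\Bigl(\frac\alpha{|\alpha|}\Bigr)^n e\Bigl(G(\alpha,\bar\alpha)+\sum_{\pp\mid\alpha}\Tr\,[F_-(\bar\alpha,\alpha)]_\pp\Bigr),
\]
with one exception: if $F_-\neq0$ and $\alpha$ is not coprime to $\bar\alpha$, put $W(\alpha)=0$. Also put $W(0)=0$.

We recall Deuring's theorem \cite[Chapter II]{silverman}. There are an integer $f\geq1$ and a set of classes in $(\OO/f)^\times$, whose members we call \emph{primary}, with the following properties. A prime $p\nmid f$ is of good reduction, and it is ordinary exactly when it splits in $K$. In that case each prime above $p$ has a unique primary generator $\pi$, and $a_p=\pi+\bar\pi$. The two primary generators are then conjugate.

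\begin{lemma}\label{lem:W}
For such $p$ and $\pi$ we have $W(\pi)+W(\bar\pi)=2e(\{F(x_p,y_p)\}_p)\cos n\theta_p$.
\end{lemma}
\begin{proof}
The prime $\pp=(\pi)$ gives an embedding $\iota\colon K\to\Q_p$ sending $(\bar\pi,\pi)$ to $(x_p,y_p)$. If $\eta\in K$ represents $[\xi]_\pp$, then $\Tr\eta\in\Z[1/p]$, and both $\eta-\xi$ and $\bar\eta$ are integral at $\pp$. Hence $\Tr[\xi]_\pp=\{\iota\xi\}_p$. Moreover $F-F_--G\in\Z[x^{\pm1},y]$, and $G(x_p,y_p)=G(\pi,\bar\pi)\in\Z[1/p]$. So $W(\pi)=(\pi/|\pi|)^ne(\{F(x_p,y_p)\}_p)$. The same holds for $\bar\pi$.
\end{proof}

From here until Subsection~\ref{sec:arch}, we assume $F_-\neq0$. Let $w$ be the largest value of $-a-b$ over the monomials $x^ay^b$ of $F_-$. Since $a<b<0$, we have $w\geq3$. We fix $0<\vartheta\leq1/2$ and set
\[
P=\lfloor X^{\vartheta/(5000w^2)}\rfloor,\qquad L=P^{1200w^2},\qquad\text{so that}\qquad L^4\leq X^\vartheta.
\]
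Let $\PP_\Z$ be the set of primes in $(P,2P]$ that split in $K$, and let $\PP_\OO$ be the set of primes of $\OO$ above them. By the prime ideal theorem, both sets have size $\asymp P/\log P$.

\subsection{Factorization along a curve}

\begin{definition}
A \emph{curve} is a polynomial $\alpha\in\OO[t]$ that has no root in common with $\bar\alpha$ and is a product of one or two polynomials of degree one in $\OO[t]$, each with coefficients of absolute value at most $X^2$. We write $\rho(\alpha)=\Res(\alpha,\bar\alpha)$. The curve is \emph{friable} if every prime power dividing the integer $|\rho(\alpha)|^2$ is at most $P^{250}$.
\end{definition}

A curve has no real roots, and $\overline{\rho(\alpha)}=\pm\rho(\alpha)$. The rational function $F_-(\bar\alpha(t),\alpha(t))$ vanishes at infinity, so it equals $U+V$, where $U$ and $V$ are the sums of its principal parts at the roots of $\alpha$ and of $\bar\alpha$, respectively. Put $R=U+\bar U\in\Q(t)$.

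\begin{lemma}\label{lem:factor}
Let $\alpha$ be a curve and let $Q=|\rho(\alpha)|^2$. For $t\in\Z$ we have
\[
W(\alpha(t))=e(\Phi(t))\prod_{p\mid Q}W_p(t),
\]
where the factors have the following properties.
\begin{enumerate}[label=(\alph*)]
\item $W_p$ is $1$-bounded and periodic modulo $p^{w^2v_p(Q)}$. If $p\nmid|\alpha(t)|^2$, then $W_p(t)=e(-\{R(t)\}_p)$.
\item $\Phi\colon\R\to\R$ is smooth. If $J\geq1$ and $t\in[0,2L]$ is at distance at least $L^{3/4}/2$ from every root of $\alpha$, then $\Phi^{(J)}(t)\ll_JX^CL^{-3J/4}$, where $C$ depends only on $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\rho=\rho(\alpha)$. We have $F_-(\bar\alpha,\alpha)=N/(\alpha\bar\alpha)^w$ with $N\in\OO[t]$ of degree less than $2w\deg\alpha$. The Sylvester matrix of $\alpha^w$ and $\bar\alpha^w$ has determinant $\pm\rho^{w^2}$. By Cramer's rule,
\begin{equation}\label{eq:UV}
U=\frac{U_0}{\rho^{w^2}\alpha^w},\qquad V=\frac{V_0}{\rho^{w^2}\bar\alpha^w},
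\end{equation}
where $U_0,V_0\in\OO[t]$ have degree less than $w\deg\alpha$ and coefficients of size $X^{O(1)}$.

Suppose $\alpha(t)$ and $\bar\alpha(t)$ are coprime. In $K/\OO$ we have
\[
\sum_{\pp\mid\alpha(t)}[U(t)+V(t)]_\pp=U(t)+\sum_{\pp\mid\alpha(t)}[V(t)]_\pp-\sum_{\pp\nmid\alpha(t)}[U(t)]_\pp .
\]
In each term of the two sums on the right, the factor $\bar\alpha^w$ or $\alpha^w$ in \eqref{eq:UV} is a unit at $\pp$. So the term at $\pp$ vanishes unless $\pp\mid\rho$, and it depends only on $t$ modulo $\pp^{w^2v_\pp(\rho)}$. Define $W_p(t)$ by summing these terms over $\pp\mid p$ and applying $e(\Tr(\cdot))$, unless some $\pp\mid p$ divides both $\alpha(t)$ and $\bar\alpha(t)$, in which case put $W_p(t)=0$. Any common prime factor of $\alpha(t)$ and $\bar\alpha(t)$ divides $\rho$. So the factorization holds for all $t\in\Z$, with
\[
\Phi(t)=R(t)+G(\alpha(t),\bar\alpha(t))+\frac n{2\pi}\arg\alpha(t).
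\]
Part (a) follows, since $\sum_{\pp\mid p}\Tr[\xi]_\pp=\{\Tr\xi\}_p$.

For (b), consider the complex disc of radius $L^{3/4}/4$ about $t$. On this disc $|\alpha|,|\bar\alpha|\geq1$, so the first two terms of $\Phi$ are holomorphic and $O(X^C)$ there. Cauchy's estimate bounds their derivatives. The derivative of $\arg\alpha(t)$ is $\sum_z\operatorname{Im}(t-z)^{-1}$, summed over the roots of $\alpha$, and so the last term satisfies the bound as well.
\end{proof}

\subsection{Nodes}

In this subsection we compute one factor $W_\ell$ more precisely. Write the part of $F_-$ of degree $-w$ as $\sum_{1\leq m<w/2}c_mx^{m-w}y^{-m}$, and put
\[
H(A,A')=\sum_{1\leq m<w/2}c_m\binom{m-w}{m-1}\Bigl(A^{-m}A'^{\,m-w}+(-1)^{w-1}A^{m-w}A'^{\,-m}\Bigr).
\]
The powers of $A$ that appear are distinct and the binomial coefficients are nonzero. Hence, for $\ell$ large and $A'\in\F_\ell^\times$, the function $H(\cdot,A')$ has $O(1)$ zeros in $\F_\ell^\times$.

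\begin{definition}\label{def:node}
A prime $\fl\in\PP_\OO$ is a \emph{node} of the curve $\alpha$ if the following hold.
\begin{enumerate}[label=(\roman*)]
\item The leading coefficients of $\alpha$ and $\bar\alpha$ are units at $\fl$.
\item There are a root $z$ of $\alpha$ and a root $z'$ of $\bar\alpha$ with $v_\fl(z-z')=1$. Every other pair of roots of $\alpha\bar\alpha$, listed with multiplicity, differs by a unit at $\fl$.
\item $H(\alpha'(z),\bar\alpha'(z'))$ is a unit at $\fl$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:node}
Let $\fl\mid\ell$ be a node of $\alpha$. There are $\lambda\in\F_\ell^\times$ and $z\in\F_\ell$ such that, for all integers $t$ outside at most four classes modulo $\ell$ and all integers $s$,
\[
W_\ell(t+\ell^{w-2}s)=W_\ell(t)\,e\bigl(\lambda s(t-z)^{-2}/\ell\bigr),
\]
where the inverse is taken in $\F_\ell$.
\end{lemma}
\begin{proof}
Embed $K$ in $\Q_\ell$ through $\fl$. By (i), all roots of $\alpha\bar\alpha$ lie in $\Z_\ell$. Consider a monomial $x^{-j}y^{-m}$ of $F_-$. By (i) and (ii),
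\[
\bar\alpha^{-j}\alpha^{-m}=(t-z)^{-m}\,Z(t)\sum_{i\geq0}\binom{-j}i(z-z')^{-j-i}(t-z)^i,
\]
where $Z\in\Z_\ell[[t-z]]$ and $Z(z)\equiv\alpha'(z)^{-m}\bar\alpha'(z')^{-j}\pmod\ell$. Only indices $i\leq m-1$ contribute to the principal part at $z$. So every contribution has valuation at least $1-w$. Equality requires $j+m=w$ and $i=m-1$, and that contribution is
\[
\binom{-j}{m-1}(z-z')^{1-w}\frac{Z(z)}{t-z}.
\]
The function $\bar U$ is the sum of the principal parts of $F_-(\alpha,\bar\alpha)$ at the roots of $\bar\alpha$. The same computation applies to it at $z'$, with the roles of $\alpha$ and $\bar\alpha$ exchanged. At the remaining roots, the principal parts have integral coefficients.

Thus $R_0=\ell^{w-1}R$ is a $\Z_\ell$-linear combination of negative powers of the $t-\zeta$, where $\zeta$ runs over the roots of $\alpha\bar\alpha$. Its reduction modulo $\ell$ is $\lambda/(t-z)$, where $\lambda$ is a unit multiple of $H(\alpha'(z),\bar\alpha'(z'))$. By (iii), $\lambda\neq0$. If $t$ is not congruent to a root, then Taylor expansion and the inequality $2(w-2)\geq w-1$ give
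\[
R_0(t+\ell^{w-2}s)\equiv R_0(t)-\ell^{w-2}\lambda s(t-z)^{-2}\pmod{\ell^{w-1}}.
\]
Now apply Lemma~\ref{lem:factor}(a).
\end{proof}

\subsection{Short sums over friable curves}

\begin{proposition}\label{prop:short}
Let $\alpha_1,\dots,\alpha_r$ be friable curves, with $r\leq4$. Suppose $\alpha_1$ has a node $\fl$ that divides none of $\rho(\alpha_2),\dots,\rho(\alpha_r)$. Let $g\colon\Z\to\mathbb C$ be $1$-bounded and periodic modulo some $q<P$, and let $\epsilon_2,\dots,\epsilon_r\in\{0,1\}$. Then for every interval $I\subseteq[L]$,
\[
\sum_{t\in I}g(t)W(\alpha_1(t))\prod_{i=2}^r\mathcal C^{\epsilon_i}W(\alpha_i(t))\ll LX^{-\delta}.
\]
\end{proposition}
\begin{proof}
Let $\ell$ be the prime below $\fl$, and let $\varphi$ be the factor $W_\ell$ attached to $\alpha_1$. Since $\bar\rho=\pm\rho$, the other curves have no factor at $\ell$. For $p\neq\ell$, the product of all the factors at $p$ is periodic modulo a power of $p$ of size at most $P^{250w^2}$. The product of these periods is $X^{O(1)}$, and $P$ is a fixed power of $X$. Grouping the factors greedily, we can write the summand as
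\[
e(\Phi(t))\,\varphi(t)\prod_{i=1}^Jb_i(t),\qquad J=O(1).
\]
Here $\Phi$ is a signed sum of the phases in Lemma~\ref{lem:factor}, and $b_i$ is $1$-bounded and periodic modulo some $q_i\leq P^{500w^2}$ coprime to $\ell$. After inserting factors $b_i=1$ with $q_i=1$, we may assume that $J$ is a fixed constant with $X^CL^{-J/4}\leq1/P$.

Call the sum $\Sigma$. Replace $t$ by $t+\sum_iq_ih_i$ and average over $h\in[\ell]^J$. The shifts are at most $L^{1/2}$, so this changes $\Sigma$ by $O(L^{1/2})$. The factor $b_i$ does not depend on $h_i$. By \eqref{eq:box} and H\"older's inequality,
\[
\Bigl|\frac\Sigma L\Bigr|^{2^J}\ll\frac1P+\frac1L\sum_{t\in I}\E_{h^0,h^1}\prod_{\sigma\in\{0,1\}^J}\mathcal C^{|\sigma|}\bigl(e(\Phi(t+s_\sigma))\varphi(t+s_\sigma)\bigr),
\]
where $s_\sigma=\sum_iq_ih_i^{\sigma_i}$. For all but $O(L^{3/4})$ values of $t$, Lemma~\ref{lem:factor}(b) shows that the $J$-fold difference $\sum_\sigma(-1)^{|\sigma|}\Phi(t+s_\sigma)$ is $O(L^{J/2}X^CL^{-3J/4})=O(1/P)$. So we may delete $\Phi$ at a cost of $O(1/P)$.

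For all but a proportion $O(1/\ell)$ of the pairs $(h^0,h^1)$, the $s_\sigma$ are distinct modulo $\ell$. Fix such a pair. Replace $t$ by $t+\ell^{w-2}s$ and average over $s\in[\ell]$, again with negligible error. By Lemma~\ref{lem:node}, this average vanishes unless $t$ lies in one of $O(1)$ excluded classes modulo $\ell$ or
\[
\sum_\sigma(-1)^{|\sigma|}(t+s_\sigma-z)^{-2}=0\quad\text{in }\F_\ell.
\]
The terms on the left have distinct poles, so this equation has $O(1)$ solutions. Hence $|\Sigma/L|^{2^J}\ll1/P$.
\end{proof}

\section{Covering a Box by Friable Lines}\label{sec:cover}

In this section we show that friable curves suffice to compute the sum of any bounded function over a box. The function $W$ plays no part here.

\subsection{Friable weights}

Our weight is an iterate of the normalized prime divisor count from the Tur\'an--Kubilius inequality.

\begin{lemma}\label{lem:weight}
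Let $P^{10}\leq T\leq X^3$. There is a function $\omega\colon\RR\to[0,\infty)$, supported on $0<|z|\leq T$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\omega(z)\ll(\log X)^{O(1)}$.
\item If $\omega(z)\neq0$, then $z$ is divisible by a member of $\PP_\RR$, and every prime power dividing the integer $|z|^d$ is at most $P^{40}$.
\item For every additive character $\chi$ of $\RR$, we have $\sum_{|z|\leq T}(\omega(z)-1)\chi(z)\ll T^dP^{-1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Identify each member of $\PP_\RR$ with a generator, and let $\lambda=\sum_{\pi\in\PP_\RR}|\pi|^{-d}\asymp1/\log P$. For $s\geq0$ put
\[
\omega_s(z)=\lambda^{-s}\,\#\{(\pi_1,\dots,\pi_s)\in\PP_\RR^s:\pi_1\cdots\pi_s\mid z\}.
\]
Then $\omega_1-1=\lambda^{-1}\sum_\pi|\pi|^{-d}\sum_\psi\psi$, where $\psi$ runs over the nontrivial characters of $\RR/\pi$. There are $O(P^2)$ characters here. They are distinct, and their frequencies in $(\R/\Z)^d$ are $(2P)^{-2}$-separated. So for all but at most one $\psi$, the frequency of $\psi\chi$ has a coordinate at distance $\gg P^{-2}$ from $0$. Summing geometric series in that coordinate, we get for $Y\geq P^4$ that
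\begin{equation}\label{eq:onestep}
\sum_{|z|\leq Y}(\omega_1(z)-1)\chi(z)\ll\frac{\log P}P\,(Y^d+P^4Y^{d-1})\ll Y^d\,\frac{\log P}P .
\end{equation}

Let $r$ be maximal with $(2P)^r\leq T^dP^{-8}$, so that $1\leq r=O(1)$. For $s<r$ we have
\[
\omega_{s+1}(z)-\omega_s(z)=\lambda^{-s}\sum_{\pi_1\cdots\pi_s\mid z}\Bigl(\omega_1\Bigl(\frac z{\pi_1\cdots\pi_s}\Bigr)-1\Bigr),
\]
and $T/|\pi_1\cdots\pi_s|\geq P^4$. Apply \eqref{eq:onestep} to each term and sum over $s$. This gives (c) with $\omega_r$ in place of $\omega$.

If $0<|z|\leq T$, then $z$ has $O(1)$ divisors in $\PP_\RR$, so $\omega_r(z)\ll(\log X)^r$. If moreover $\omega_r(z)\neq0$, then $z/(\pi_1\cdots\pi_r)$ has norm at most $T^dP^{-r}\leq2^{r+1}P^9$. So every prime factor of $z$ in $\RR$ has norm at most $P^{10}$.

Define $\omega$ from $\omega_r$ by setting it to zero for $|z|>T$, for $z=0$, and for $z$ divisible by a prime power of $\RR$ of norm greater than $P^{20}$. Then (a) and (b) hold. We have $\omega_r(0)\ll P^r\leq T^dP^{-8}$. Any other $z$ with $|z|\leq T$ at which the value changed is divisible by some $u^2$ with $|u|^d>P^6$, and there are $O(T^dP^{-6})$ such $z$. So (c) is preserved.
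\end{proof}

\subsection{Weights of determinants}

The next lemma is a simple instance of concatenation, in which averaging over directions turns directional box norms into a global norm. Arguments of this type appear in \cite{pp,gs}.

\begin{lemma}\label{lem:det}
Let $X^\vartheta\leq B_1,B_2\leq X$, let $D_i=B_i/L$, and let $T\asymp B_1B_2/L$. Let $\omega$ be as in Lemma~\ref{lem:weight}, and put $g(z)=\omega(z)-1$ for $|z|\leq T$ and $g(z)=0$ otherwise. Then for all $1$-bounded functions $a,b$ on $\RR^2$,
\[
\E\,a(x,x')\,b(y,y')\,g(xy'-x'y)\ll X^\varepsilon P^{-1/8},
\]
where the average is over $x\in\BB(2B_1)$, $x'\in\BB(D_1)$, $y\in\BB(2B_2)$ and $y'\in\BB(D_2)$.
\end{lemma}
\begin{proof}
We discard the pairs $(x',y')$ with $x'y'=0$, a proportion $O(1/P)$. For the others put $c=x'/\gcd(x',y')$. By the divisor bound, the mean of $(D_1/|c|)^d$ is $O(X^\varepsilon)$. So we may also discard the pairs with $(D_1/|c|)^d>P^{1/2}$.

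Fix a remaining pair, and let $\Sigma(x',y')$ be the average over $x$ and $y$. Extend $a(\cdot,x')$ and $b(\cdot,y')$ by zero outside their boxes. Replace $(x,y)$ by $(x+x_0,y+y_0)$ and average over $x_0\in\BB(B_1)$ and $y_0\in\BB(B_2)$. By \eqref{eq:box} and H\"older's inequality,
\[
|\Sigma(x',y')|^4\ll\E_{x\in\BB(3B_1),\,y\in\BB(3B_2)}\,\Xi(xy'-x'y),
\]
where
\[
\Xi(z)=\E_{x_1,x_2\in\BB(B_1)}\Bigl(\E_{y_0\in\BB(B_2)}\,g(z+x_1y'-x'y_0)\,g(z+x_2y'-x'y_0)\Bigr)^2\geq0.
\]
The value of $xy'-x'y$ determines $x$ modulo $c$, and $x$ then determines $y$. So each value has probability $\ll(|c|B_2)^{-d}\ll P^{1/2}T^{-d}$. Therefore
\[
|\Sigma(x',y')|^4\ll P^{1/2}T^{-d}\sum_z\Xi(z)=P^{1/2}T^{-d}\,\E_{x_1,x_2}\,\Theta_{x'}\bigl((x_2-x_1)y'\bigr),
\]
where
\[
\Theta_{x'}(h)=\sum_z\bigl(\E_{y_0}\,g(z-x'y_0)\,g(z+h-x'y_0)\bigr)^2 .
\]
We have $0\leq\Theta_{x'}(h)\ll X^\varepsilon T^d$. Now average over all nonzero $x',y'$. By the divisor bound, $(x_2-x_1)y'$ takes each nonzero value with probability $O(X^\varepsilon T^{-d})$, and it vanishes with probability $O(1/P)$. So the mean of $|\Sigma|^4$ over the remaining pairs is
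\[
\ll X^\varepsilon P^{1/2}\Bigl(\frac1P+T^{-2d}\,\E_{x'}\sum_h\Theta_{x'}(h)\Bigr).
\]
Put $\gamma(k)=\sum_zg(z)g(z+k)$. Expanding the square gives $\sum_h\Theta_{x'}(h)=\E_{y_1,y_2}\gamma(x'(y_1-y_2))^2$. The same use of the divisor bound shows that the mean of this over $x'$ is
\[
\ll X^\varepsilon\Bigl(\frac{T^{2d}}P+T^{-d}\sum_k\gamma(k)^2\Bigr).
\]
Finally, $\sum_k\gamma(k)^2=\int|\hat g|^4\ll X^\varepsilon T^{3d}/P$ by Lemma~\ref{lem:weight}(c) and Parseval's identity. So the mean of $|\Sigma|^4$ is $O(X^\varepsilon P^{-1/2})$.
\end{proof}

\subsection{Averaging along lines}

Lemma~\ref{lem:det} only allows test functions of product form. In this subsection we remove that restriction, using the fact that a determinant does not change when the base point moves along its line.

\begin{lemma}\label{lem:lines}
Let $s\leq4$ and $X^\vartheta\leq B_1,\dots,B_s\leq X$. Let $\XX$, $\XX_2$ and $\Gamma$ be the sets of integer points in $\prod_i[-B_i,B_i]$, in $\prod_i[-2B_i,2B_i]$ and in $\prod_i[-B_i/L,B_i/L]$, respectively. Let $\Omega\colon\Z^s\times\Gamma\to\R$ satisfy $\Omega\ll X^\varepsilon$ and $\Omega(x+\gamma,\gamma)=\Omega(x,\gamma)$. Suppose that
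\begin{equation}\label{eq:hyp}
\E_{x\in\XX_2,\,\gamma\in\Gamma}\,\Omega(x,\gamma)\,e(\xi\cdot x+\xi'\cdot\gamma)\ll P^{-1/9}\qquad\text{for all }\xi,\xi'\in\R^s.
\end{equation}
Then for every $1$-bounded $\varphi$ supported on $\XX$,
\[
\sum_{x\in\XX}\E_\gamma\,\Omega(x,\gamma)\varphi(x)=\sum_{x\in\XX_2}\E_\gamma\,\Omega(x,\gamma)\,\E_{t\in[L]}\varphi(x+t\gamma)\ll|\XX|\,P^{-1/500}.
\]
\end{lemma}
\begin{proof}
The equality follows from the invariance of $\Omega$. Put $\eta=P^{-1/400}$, and let $\mathfrak M$ be the set of $\xi\in(\R/\Z)^s$ with $\E_\gamma|\E_te(t\xi\cdot\gamma)|^2\geq\eta^2$. Split the Fourier integral $\varphi(x)=\int\hat\varphi(\xi)e(\xi\cdot x)\,d\xi$ into $\mathfrak M$ and its complement. By Cauchy--Schwarz and Parseval's identity, the complement contributes $O(X^\varepsilon\eta|\XX|)$. By \eqref{eq:hyp}, the set $\mathfrak M$ contributes $O(\operatorname{meas}(\mathfrak M)|\XX|^2P^{-1/9})$. Since $1/9-32/400>1/500$, it suffices to prove that $\operatorname{meas}(\mathfrak M)\ll\eta^{-32}/|\XX|$.

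Let $\xi\in\mathfrak M$. Expanding the square, we find $\gg\eta^2L$ integers $u\in[L]$ with $|\E_\gamma e(u\xi\cdot\gamma)|\gg\eta^2$. Fix a coordinate $i$. For each such $u$ there is an integer $c_u$ with
\[
|u\xi_i-c_u|\ll\eta^{-2}L/B_i\leq\eta^{-2}L^{-3}.
\]
Any two of the fractions $c_u/u$ differ by less than $L^{-2}$, so they all equal one reduced fraction $c/q$. Every such $u$ is a multiple of $q$, so $q\ll\eta^{-2}$. Taking the largest $u$ gives $|\xi_i-c/q|\ll\eta^{-4}/B_i$. Thus $\xi_i$ lies in a fixed set of measure $O(\eta^{-8}/B_i)$. Multiplying over $i$ finishes the proof.
\end{proof}

A \emph{random line of size $B$} is a polynomial $\bmu(t)=\mu+t\mu'\in\OO[t]$, with $\mu\in\BB(2B)$ and $\mu'\in\BB(B/L)$ chosen uniformly and independently. For two such polynomials we put $\Res(\bmu,\bnu)=\mu\nu'-\mu'\nu$.

\begin{proposition}\label{prop:cover}
Let $\bmu,\bnu$ be independent random lines of sizes $B_1,B_2\in[X^\vartheta,X]$. There are nonnegative weights $\Omega_1(\bmu),\Omega_2(\bmu,\bnu)\ll X^\varepsilon$ with the following properties.
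\begin{enumerate}[label=(\alph*)]
\item If $\Omega_1(\bmu)\neq0$, then $\bmu$ is a friable curve and a member of $\PP_\OO$ divides $\Res(\bmu,\bar\bmu)$. For $1$-bounded $\varphi$ supported on $\BB(B_1)$,
\[
\frac1{|\BB(2B_1)|}\sum_\mu\varphi(\mu)=\E_\bmu\,\Omega_1(\bmu)\,\E_{t\in[L]}\varphi(\bmu(t))+O(P^{-1/500}).
\]
\item If $\Omega_2(\bmu,\bnu)\neq0$, then $\bmu\bar\bnu$ is a friable curve and a member of $\PP_\OO$ divides $\Res(\bmu,\bnu)$. For $1$-bounded $\varphi$ supported on $\BB(B_1)\times\BB(B_2)$,
\[
\frac{\sum_{\mu,\nu}\varphi(\mu,\nu)}{|\BB(2B_1)|\,|\BB(2B_2)|}=\E_{\bmu,\bnu}\,\Omega_2(\bmu,\bnu)\,\E_{t\in[L]}\varphi(\bmu(t),\bnu(t))+O(P^{-1/500}).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Write $\mu=x+y\tau$ and $\mu'=x'+y'\tau$, and put $v(\bmu)=xy'-x'y\in\Z$. Then $\Res(\bmu,\bar\bmu)=(\bar\tau-\tau)v(\bmu)$. By multiplicativity of resultants,
\[
\rho(\bmu\bar\bnu)=\pm(\bar\tau-\tau)^2\,v(\bmu)\,v(\bnu)\,|\Res(\bmu,\bnu)|^2 .
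\]
Apply Lemma~\ref{lem:weight} three times: on $\Z$ with $T=cB_1^2/L$, on $\Z$ with $T=cB_2^2/L$, and on $\OO$ with $T=cB_1B_2/L$. Here $c$ is a constant large enough that these values of $T$ bound $|v(\bmu)|$, $|v(\bnu)|$ and $|\Res(\bmu,\bnu)|$. Let $\omega^{(1)},\omega^{(2)},\omega^{(3)}$ be the three weights evaluated at $v(\bmu)$, $v(\bnu)$ and $\Res(\bmu,\bnu)$. Set $\Omega_1=\omega^{(1)}$ and $\Omega_2=\omega^{(1)}\omega^{(2)}\omega^{(3)}$. The claims about their supports follow from Lemma~\ref{lem:weight}(b).

All three determinants are invariant under $(\mu,\nu)\mapsto(\mu+\mu',\nu+\nu')$. The two displayed formulas are exact if the weight is replaced by $1$. By Lemma~\ref{lem:lines}, it remains to check \eqref{eq:hyp} for $\Omega_1-1$ and for
\[
\Omega_2-1=\omega^{(1)}\omega^{(2)}(\omega^{(3)}-1)+\omega^{(1)}(\omega^{(2)}-1)+(\omega^{(1)}-1).
\]
The character in \eqref{eq:hyp} is a product over the coordinates. So Lemma~\ref{lem:det} with $\RR=\Z$ handles $\omega^{(1)}-1$. It also handles the middle term, for each fixed $\bmu$. For the first term, use Lemma~\ref{lem:det} with $\RR=\OO$, absorbing $\omega^{(1)}$ into $a$ and $\omega^{(2)}$ into $b$. In each case the bound is $O(X^\varepsilon P^{-1/8})$.
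\end{proof}

\section{Equidistribution over Primes}\label{sec:primes}

The aim of this section is to prove the following two estimates and then to pass to primes.

\begin{proposition}\label{prop:types}
Let $F$ be nontrivial.
\begin{enumerate}[label=(\Roman*)]
\item There is $\delta>0$ such that for all $Y\leq X$, all positive integers $q\leq X^\delta$ and all $\alpha_0\in\OO$,
\[
\sum_{\substack{|\alpha|^2\leq Y\\ \alpha\equiv\alpha_0\ (q)}}W(\alpha)\ll X^{1-\delta}.
\]
\item For each $0<\vartheta\leq1/2$ there is $\delta>0$ such that for all $B_1,B_2\in[X^\vartheta,X]$ and all $1$-bounded functions $a,b$ on $\OO$,
\[
\sum_{\mu\in\BB(B_1)}\sum_{\nu\in\BB(B_2)}a(\mu)b(\nu)W(\mu\bar\nu)\ll(B_1B_2)^2X^{-\delta}.
\]
\end{enumerate}
\end{proposition}

\subsection{Nodes of random curves}

\begin{lemma}\label{lem:generic}
Let $\bmu_1,\bmu_2,\bnu_1,\bnu_2$ be independent random lines with sizes in $[X^\vartheta,X]$. Outside an event of probability $O(1/P)$, the following hold for every $\fl\in\PP_\OO$.
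\begin{enumerate}[label=(\alph*)]
\item If $\fl\mid\Res(\bmu_1,\bar\bmu_1)$, then $\fl$ is a node of $\bmu_1$.
\item If $\fl\mid\Res(\bmu_1,\bnu_1)$, then $\fl$ is a node of $\bmu_1\bar\bnu_1$, and $\fl\nmid\rho(\bmu_i\bar\bnu_j)$ for $(i,j)\neq(1,1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to show that each statement fails with probability $O(\ell^{-2})$ for a given $\fl\mid\ell$. The map $\xi\mapsto(\xi,\bar\xi)\bmod\fl^2$ identifies $\OO/\ell^2$ with $(\Z/\ell^2)^2$, and all our boxes have sides longer than $\ell^2$. So, at the cost of a constant factor, we may treat the four lines and their four conjugates as eight independent uniform polynomials of degree at most one over $\Z/\ell^2$.

In each part, the hypothesis is that a specified pair of these polynomials has determinant divisible by $\ell$. The probability that this holds and some leading coefficient is divisible by $\ell$ is $O(\ell^{-2})$. Condition on all leading coefficients being units. Then the leading coefficients and the roots are independent and uniform, and the hypothesis says that two specified roots $z,z'$ agree modulo $\ell$. The probability that they agree modulo $\ell^2$, or that they and a second pair of roots both agree modulo $\ell$, is $O(\ell^{-2})$.

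Outside these events we have (i) and (ii) of Definition~\ref{def:node}. We also have the last claim of (b), since the pair $\bmu_1,\bnu_1$ does not enter the other three resultants. Finally, let $\alpha$ be $\bmu_1$ or $\bmu_1\bar\bnu_1$, and fix everything except the leading coefficient of $\bmu_1$ modulo $\fl$. Then $\alpha'(z)$ is a fixed unit times this coefficient, while $\bar\alpha'(z')$ is a fixed unit. So (iii) fails with conditional probability $O(1/\ell)$.
\end{proof}

\subsection{Linear and bilinear sums}

\begin{proof}[Proof of Proposition~\ref{prop:types} when $F_-\neq0$]
For (I), take $\vartheta=1/2$ and assume $q<P$. Let $\varphi$ be $W$ times the indicator function of the range of summation. It is supported on $\BB(B_1)$ for some $B_1\asymp X^{1/2}$ with $B_1\geq X^{1/2}$. By Proposition~\ref{prop:cover}(a),
\[
\frac1X\sum_\alpha\varphi(\alpha)\ll\E_\bmu\,\Omega_1(\bmu)\,\bigl|\E_{t\in[L]}\varphi(\bmu(t))\bigr|+P^{-1/500}.
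\]
The lines for which Lemma~\ref{lem:generic}(a) fails contribute $O(X^\varepsilon/P)$. Every other line with $\Omega_1(\bmu)\neq0$ is a friable curve with a node. On such a line, the size condition restricts $t$ to an interval and the congruence is periodic modulo $q$. So Proposition~\ref{prop:short} bounds the inner average by $O(X^{-\delta})$.

For (II), apply Proposition~\ref{prop:cover}(b) to the summand. It remains to bound
\[
\E_{t\in[L]}\,\E_{\bmu,\bnu}\,a(\bmu(t))\,b(\bnu(t))\,\Omega_2(\bmu,\bnu)\,W(\bmu(t)\bar\bnu(t)),
\]
where $a$ and $b$ are set to zero outside their boxes. For each $t$, apply \eqref{eq:box} in the variables $\bmu$ and $\bnu$. By H\"older's inequality in $t$, the fourth power of the absolute value of this average is at most
\[
\E_{\bmu_1,\bmu_2,\bnu_1,\bnu_2}\prod_{i,j=1}^2\Omega_2(\bmu_i,\bnu_j)\cdot\Bigl|\E_{t\in[L]}\prod_{i,j=1}^2\mathcal C^{i+j}W(\bmu_i(t)\bar\bnu_j(t))\Bigr|.
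\]
The quadruples for which Lemma~\ref{lem:generic}(b) fails contribute $O(X^\varepsilon/P)$. For any other quadruple of nonzero weight, the four curves $\bmu_i\bar\bnu_j$ are friable, and $\bmu_1\bar\bnu_1$ has a node that divides none of the other three resultants. Proposition~\ref{prop:short} bounds the inner average by $O(X^{-\delta})$.
\end{proof}

\subsection{The archimedean case}\label{sec:arch}

In this subsection $F_-=0$, so $F_+\neq0$. Every monomial of $G$ has a negative exponent, and some monomial of $G$ has positive total degree. We use van der Corput's derivative test \cite[Theorems 5.9 and 5.13]{titchmarsh}: if $j\geq2$, $\kappa=2^{j-1}$, and a smooth real function $\phi$ satisfies $\lambda\leq|\phi^{(j)}|\leq h\lambda$ on an interval of length $N\geq1$, then on that interval
\begin{equation}\label{eq:vdc}
\sum_te(\phi(t))\ll h^{2/\kappa}N\lambda^{1/(2\kappa-2)}+N^{1-2/\kappa}\lambda^{-1/(2\kappa-2)}.
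\end{equation}

\begin{lemma}\label{lem:arch}
For each $C\geq1$ there is $\delta>0$ with the following property. Let $\Psi(z)=\sum c_{ab}z^a\bar z^b$ be real-valued and involve only the exponents $(a,b)$ that occur in $G$. Suppose that all $|c_{ab}|\leq B^C$, and that $|c_{ab}|\geq1$ for some pair with $a+b\geq1$. Then for every convex set $\mathcal K$ in the disc $|z|\leq B$, every positive integer $q\leq B^\delta$ and every $z_0\in\OO$,
\[
\sum_{\substack{z\in\mathcal K\cap\OO,\ z\neq0\\ z\equiv z_0\ (q)}}e(\Psi(z))\ll_C B^{2-\delta}.
\]
The same bound holds with the factor $(z/|z|)^n$ inserted.
\end{lemma}
\begin{proof}
Let $M=\max|c_{ab}|B^{a+b}$, so that $B\leq M\leq B^{O(1)}$. Choose $j$ with $B^{-3/2}<MB^{-j}\leq B^{-1/2}$. Then $2\leq j=O(1)$. The largest coefficient of $\psi(\zeta)=\Psi(B\zeta)/M$ has absolute value $1$.

The horizontal derivative $\partial=\partial_\zeta+\partial_{\bar\zeta}$ raises the order of a pole in $\zeta$ or in $\bar\zeta$. So $\partial^j$ is injective on the finite-dimensional space spanned by our monomials. Hence $\partial^j\psi=\Pi/|\zeta|^{2s}$, where $s=O(1)$ and $\Pi$ is a real polynomial in $\operatorname{Re}\zeta,\operatorname{Im}\zeta$ of bounded degree whose largest coefficient has size $\asymp1$.

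A real polynomial of degree at most $D$ in one variable, with a coefficient of size $A$, is at most $\eta A$ in absolute value only on $O_D(1)$ subintervals of $[-1,1]$ of total length $O_D(\eta^{1/D})$. Apply this fact first in $\operatorname{Im}\zeta$ and then in $\operatorname{Re}\zeta$, and also remove the rows with $|\operatorname{Im}\zeta|\leq B^{-\varepsilon}$. We discard $O(B^{2-c\varepsilon})$ points of $\OO$ in this way, for some constant $c>0$. Each remaining horizontal row consists of $O(1)$ intervals on which $B^{-\varepsilon}\ll|\partial^j\psi|\ll B^{2s\varepsilon}$.

Suppose $q\leq B^\varepsilon$. On each interval, \eqref{eq:vdc} applies to $t\mapsto\Psi(z+qt)$ with $N\ll B$, $h=B^{O(\varepsilon)}$ and $B^{-3/2-\varepsilon}\ll\lambda\ll B^{-1/2+O(\varepsilon)}$. Since $\frac32/(2\kappa-2)<2/\kappa$, this saves a power of $B$ once $\varepsilon$ is fixed small enough. The factor $(z/|z|)^n$ has bounded variation on each row, so partial summation gives the last claim.
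\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:types} when $F_-=0$]
Part (I) is Lemma~\ref{lem:arch} with $\Psi(z)=G(z,\bar z)$ and $B=X^{1/2}$.

For (II), absorb the angular factor into the coefficients. By Cauchy--Schwarz, the square of the absolute value of the sum is
\[
\ll B_2^2\sum_{\mu_1,\mu_2\in\BB(B_1)\setminus\{0\}}\Bigl|\sum_{\nu\in\BB(B_2)\setminus\{0\}}e\bigl(G(\mu_1\bar\nu,\bar\mu_1\nu)-G(\mu_2\bar\nu,\bar\mu_2\nu)\bigr)\Bigr|.
\]
Fix a monomial of $G$ of total degree $r\geq1$. As a function of $z=\bar\nu$, the phase has a corresponding coefficient of absolute value at least $\bigl||\mu_1|^r-|\mu_2|^r\bigr|\geq\bigl||\mu_1|-|\mu_2|\bigr|$. This is at least $1$ for all but a proportion $O(1/B_1)$ of the pairs. All coefficients are at most $X^{O(1)}\leq B_2^{O(1/\vartheta)}$. So Lemma~\ref{lem:arch} applies to the inner sum for the remaining pairs.
\end{proof}

\subsection{Main results}

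\begin{theorem}\label{thm:main}
Let $E/\Q$ be an elliptic curve with complex multiplication, and let $F\in\Z[x^{\pm1},y^{\pm1}]$. If $F$ is nontrivial, then for every integer $n$ there is $\delta>0$ such that
\[
\sum_{\substack{p\leq X\\ p\text{ ordinary}}}e\bigl(\{F(x_p,y_p)\}_p\bigr)\cos n\theta_p\ll X^{1-\delta},
\]
and the pairs $(\theta_p,\{F(x_p,y_p)\}_p)$ are equidistributed in $[0,\pi]\times\R/\Z$. If $F$ is trivial, then $\{F(x_p,y_p)\}_p$ is not equidistributed, and its limiting law is given by Lemma~\ref{lem:trivial}.
\end{theorem}
\begin{proof}
Let $F$ be nontrivial. For a nonzero ideal $\mathfrak a$ of $\OO$, let $\widetilde W(\mathfrak a)$ be the sum of $W(\alpha)$ over the primary generators $\alpha$ of $\mathfrak a$. It is bounded, since $\OO^\times$ is finite. Let $\Lambda$ and $\mu_K$ be the von Mangoldt and M\"obius functions of $K$. We claim that
\begin{equation}\label{eq:vm}
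\sum_{N\mathfrak a\leq X}\Lambda(\mathfrak a)\widetilde W(\mathfrak a)\ll X^{1-\delta}.
\end{equation}

Let $\delta_1<1$ be the exponent in Proposition~\ref{prop:types}(I), and put $Z=X^{\delta_1/12}$. With subscripts denoting restrictions on the norm, Vaughan's identity reads
\[
\Lambda=\Lambda_{\leq Z}+\mu_{K,\leq Z}*\log N-\mu_{K,\leq Z}*\Lambda_{\leq Z}*1+\mu_{K,>Z}*(\Lambda_{>Z}*1).
\]
The first term contributes $O(Z)$. After partial summation, the second and third terms reduce to sums of $\widetilde W$ over the multiples of an ideal $\mathfrak d$ with $N\mathfrak d\leq Z^2$, up to some norm $Y\leq X$. Being primary and divisible by $\mathfrak d$ is a condition modulo $q=fN\mathfrak d$, which allows $O(Z^4)$ classes. By (I), these terms contribute $O(Z^6X^{1-\delta_1+\varepsilon})$ in total.

The last term is a bilinear sum over ideals $\mathfrak m,\mathfrak n$ of norm greater than $Z$, with coefficients $O(X^\varepsilon)$. Split both norms into dyadic ranges, and remove the condition $N\mathfrak m\,N\mathfrak n\leq X$ by Perron's formula at the cost of a factor $O(\log X)$. Fix a generator $\mu$ of each $\mathfrak m$, let $\bar\nu$ run over the generators of $\mathfrak n$, and split $\mu$ and $\nu$ into classes modulo $f$. The resulting sums are covered by (II), with $\vartheta=\delta_1/24$ and $(B_1B_2)^2\ll X$. This proves \eqref{eq:vm}.

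Prime powers and non-split primes contribute $O(X^{1/2+\varepsilon})$ to \eqref{eq:vm}. Lemma~\ref{lem:W} and partial summation now give the stated bound. By Lemma~\ref{lem:decomp}, it also holds for $hF$ whenever $h\neq0$. Together with Hecke's theorem for $h=0$, this gives the joint equidistribution by Weyl's criterion. The trivial case is Lemma~\ref{lem:trivial}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:powers}]
We have $u_p^k/p^m=x_p^{k-m}y_p^{-m}$. The monomial $x^{k-m}y^{-m}$ is of the type allowed in $F_-$ if $k<0$, and of the type allowed in $F_+$ if $k>2m$. If $0<k<m$, then by \eqref{eq:swap} it differs by a trivial polynomial from $-x^{-m}y^{k-m}$, which is of the first type. In the remaining cases, $k=0$ and $m\leq k\leq2m$, it is trivial. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:digits}]
For (a), we have $d_i(p)/p\equiv\{u_p/p^{i+1}\}_p+O(1/p)\pmod 1$ and $u_p/p^{i+1}=x_p^{-i}y_p^{-i-1}$. By \eqref{eq:swap}, the polynomial $F=\sum_{i=1}^rh_ix^{-i}y^{-i-1}$ has $F_-=-\sum_ih_ix^{-i-1}y^{-i}$. So $F$ is nontrivial for every nonzero $h\in\Z^r$, and Weyl's criterion applies.

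For (b), we use the classical congruences of Jacobi and Gauss (see \cite[Chapter 9]{bew}), which express the Hasse invariants of two CM curves. The curve $X^3+Y^3+Z^3=0$ is ordinary at the primes $p\equiv1\pmod3$, and there
\[
a_p\equiv\frac{(p-1)!}{\left(\frac{p-1}3\right)!^{\,3}}\pmod p .
\]
The curve $Y^2=X^3-X$ is ordinary at the primes $p\equiv1\pmod4$, and there
\[
a_p\equiv\pm\binom{(p-1)/2}{(p-1)/4}\pmod p .
\]
Wilson's theorem gives $(p-1)!\equiv-1$, and also $\left(\frac{p-1}2\right)!^{\,2}\equiv-1$ when $p\equiv1\pmod4$. Hence $\left(\frac{p-1}3\right)!^{\,3}\equiv-u_p^{-1}$ for the first curve and $\left(\frac{p-1}4\right)!^{\,4}\equiv-u_p^{-2}$ for the second. Both sequences are equidistributed modulo $p$ by Theorem~\ref{thm:powers}.
\end{proof}

\end{document}
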